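\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\PM}{\mathbb PM}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Eb}{\mathbf E}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\title{Forward SRB measures for smooth endomorphisms of surfaces}
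\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Burguet's theorem on SRB measures to $C^\infty$ surface maps that may be non-invertible and have critical points. We assume one positive Lyapunov exponent, with no dominated splitting and no condition on the sign of the second exponent. The only obstruction to the existence of a physical SRB measure is a laminar measure: a measure without negative exponents that is carried by smooth unstable curves whose direction does not depend on the past. In its absence, finitely many SRB measures attract almost every point with exponent above a given positive number and Jacobian decaying at most exponentially. Generic maps have no laminar measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{Introduction}

Let $M$ be a closed surface and $f:M\to M$ a $C^\infty$ map. The \emph{basin} $\cB(\mu)$ of an invariant probability $\mu$ consists of the points $x$ for which $\frac1n\sum_{i<n}\delta_{f^ix}\to\mu$. The measure is \emph{physical} if its basin has positive area. For $a\ge0$ put
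\[
A_a=\Big\{x\in M:\ \limsup_{n\to\infty}\tfrac1n\log\|Df^n_x\|>a\Big\}.
\]

Viana \cite{Via} conjectured that a smooth map with non-zero Lyapunov exponents almost everywhere has an SRB measure. A partially hyperbolic counterexample has recently been announced \cite{NE}. For surface diffeomorphisms, however, one exponent is enough.

\begin{thm}[Burguet \cite{Bur}; see also Buzzi--Crovisier--Sarig \cite{BCS}]\label{thm:burguet}
If $f$ is a $C^\infty$ surface diffeomorphism, almost every point of $A_0$ is in the basin of an ergodic hyperbolic SRB measure.
\end{thm}

Janeiro and Saghin \cite{JS} adapted this construction to the \emph{backward} orbits of local diffeomorphisms of the torus. They point out that their methods give no information on forward orbits. This paper treats the forward problem.

In dimension one it was solved by Delplanque \cite{Del}. In dimension two, Tsujii \cite{Ts1} proved that generic partially hyperbolic endomorphisms have finitely many physical measures, attracting almost every point. Other results require expansion in all directions, either along typical orbits \cite{ABV} or on average over preimages \cite{Ts2,And}. For diffeomorphisms in any dimension, Ben Ovadia and Burguet \cite{BOB} obtain measures that are smooth along unstable disks from expansion alone, and SRB measures when the remaining directions contract.

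Theorem \ref{thm:burguet} is false for endomorphisms: the map $(x,y)\mapsto(2x,y)$ of the torus has $A_0=M$ and no physical measure. For a diffeomorphism, Ruelle's inequality for $f^{-1}$ makes the second exponent of the constructed measure negative, and stable manifolds then fill the basin. For an endomorphism this exponent may be zero or positive. We show that the example above displays the only thing that can prevent the existence of an SRB measure.

Let $\pi:\PM\to M$ be the bundle of tangent lines. If $\xi\in\PM$ is spanned by a unit vector $v\in T_xM$, put $\varphi(\xi)=\log|Df_xv|$. The projective action $F$ of $Df$ is defined where $\varphi>-\infty$. For a curve $\gamma$, let $\hat\gamma(u)\in\PM$ be its tangent line at the parameter $u$. The Lyapunov exponents of an ergodic measure $\mu$ are $\chi^+(\mu)\ge\chi^-(\mu)\ge-\infty$. We regard $M$ as a submanifold of some $\rr^N$, with the induced metric.

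\begin{defn}\label{def:gibbs}
An \emph{unstable arc} is a sequence $\Gamma=(\Gamma_j)_{j\ge0}$ of $C^\infty$ immersions $[0,1]\to M$ with $f\circ\Gamma_{j+1}=\Gamma_j$, such that for some $\kappa<1$ and some constants $C_q$,
\[
\|\Gamma_j^{(q)}\|_\infty\le C_q\kappa^{qj}\qquad(q\ge1,\ j\ge0).
\]
A \emph{$u$-Gibbs state} is an ergodic $F$-invariant probability $m$ on $\PM$ with $\chi(m):=\int\varphi\,dm>0$ and the following property. For some non-zero finite measure $\rho$ on unstable arcs, the image of $\rho\times\Leb$ under $(\Gamma,u)\mapsto(\hat\Gamma_j(u))_{j\ge0}$ is bounded above by the lift of $m$ to the space of backward orbits.
\end{defn}

These are versions of the generalized $u$-Gibbs measures of \cite{BOB}.

\begin{defn}
An ergodic measure $\mu$ is \emph{SRB} if one of the following holds:
\begin{itemize}
\item $\mu=\pi_*m$ for a $u$-Gibbs state $m$, and $\chi^-(\mu)<0$;
\item $\mu$ is absolutely continuous, $\chi^+(\mu)>0$ and $\chi^-(\mu)\ge0$.
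\end{itemize}
A \emph{laminar measure} is the projection $\mu$ of a $u$-Gibbs state $m$ of some iterate of $f$, such that $\chi^-(\mu)\ge0$ and $m$ is carried by the graph of a measurable line field on $M$.
\end{defn}

An SRB measure of the first kind is hyperbolic, and its arcs lie in its one-dimensional unstable manifolds, so this is the usual notion. Both kinds are physical, by Proposition \ref{prop:saddle} and by Birkhoff's theorem respectively. For a laminar measure, typical points have many pasts, yet all of them give the same unstable direction. Length on a horizontal circle in the example above is laminar.

\subsection{Main result}

Put
\[
\cJ=\Big\{x\in M:\ \liminf_{n\to\infty}\tfrac1n\log|\det Df^n_x|>-\infty\Big\}.
\]
For local diffeomorphisms, which are the maps considered in \cite{JS}, we have $\cJ=M$.

\begin{thmx}\label{thm:A}
Let $f$ be a $C^\infty$ map of a closed surface. Let $\Delta$ be a compact set with $f(\Delta)\subset\Delta$ that carries no laminar measure.
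\begin{enumerate}
\item If $\Delta\cap A_0$ has positive area, then $\Delta$ carries an SRB measure.
\item For every $a>0$, the basins of finitely many SRB measures cover almost every point of $\Delta\cap A_a\cap\cJ$.
\end{enumerate}
For $f$ in a residual subset of $C^\infty(M,M)$, the hypothesis holds with $\Delta=M$.
\end{thmx}

\begin{corol}\label{cor}
Let $f$ be a $C^\infty$ map of a closed surface.
\begin{enumerate}
\item Suppose $|\det Df|\le1$ on a compact forward invariant set $\Delta$. Then for every $a>0$, the basins of finitely many hyperbolic SRB measures cover almost every point of $\Delta\cap A_a$.
\item Suppose $f$ is a local diffeomorphism without laminar measures and $\inf_x\|Df^n_x\|$ grows exponentially, as happens when $f$ expands area. Then $f$ has finitely many physical measures, all of them SRB, and their basins cover almost every point.
\end{enumerate}
\end{corol}

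\subsection{Existence, basins and genericity}

Theorem \ref{thm:A} rests on three results. The first two hold for every $C^\infty$ surface map.

\begin{thmx}[Existence]\label{thm:B}
For almost every $x\in A_0$, the limit set $\omega(x)$ carries an SRB measure or a laminar measure.
\end{thmx}

\begin{thmx}[Basins]\label{thm:C}
For almost every $x\in A_0\cap\cJ$, either $x$ is in the basin of an SRB measure or $\omega(x)$ carries a laminar measure.
\end{thmx}

\begin{thmx}[Genericity]\label{thm:D}
The maps that have a laminar measure form a meager subset of $C^\infty(M,M)$.
\end{thmx}

\begin{rmk}
The set $\cJ$ is used only for the basins of absolutely continuous measures. We do not know whether it can be omitted. As in Theorem \ref{thm:burguet}, the positive exponent is a hypothesis.
\end{rmk}

\subsection{Ideas of the proofs}

We cut the images of a curve into pieces of bounded geometry, following Yomdin \cite{Yom}, Burguet \cite{Bur} and, for critical points, Delplanque \cite{Del}. As in \cite{BOB}, limits of large pieces give $u$-Gibbs states directly. We do this along individual orbits, using a law of large numbers.

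If the unstable direction depends on the past, two transverse families of curves carry a common measure, which must be absolutely continuous. This principle appears in Tsujii's work \cite{Ts1}, in random dynamics \cite{BLOR} and in geometric measure theory \cite{ACP}. The alternative between a random and a non-random line field is familiar from Brown--Rodriguez Hertz \cite{BRH}, and a related one is proposed in \cite{BOB}.

The main new step is Theorem \ref{thm:C} near a measure with a zero exponent. Such a measure has neither stable manifolds nor two-dimensional unstable ones. Knowing the unstable direction reduces the number of possible pasts exponentially. Where the image of a curve has high density, its direction is essentially determined by its position. Hence high density forces entropy to grow, and cannot last. Once the density is bounded, orbits come exponentially close to typical points and follow them for a long time. A renewal argument shows that they eventually follow one forever.

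For Theorem \ref{thm:D}, a laminar measure yields two unstable arcs with different pasts and contact of infinite order. A small, rapidly oscillating perturbation rules this out.

\subsection{Organization of the paper}

Section \ref{sec:gibbs} contains basic facts on $u$-Gibbs states, and Section \ref{sec:yomdin} the subdivision of curves. Theorems \ref{thm:B}, \ref{thm:C} and \ref{thm:D} are proved in Sections \ref{sec:B}, \ref{sec:C} and \ref{sec:D}. Theorem \ref{thm:A} and Corollary \ref{cor} follow in Section \ref{sec:A}.

\section{$u$-Gibbs states}\label{sec:gibbs}

Let $\Pi$ be the nearest point projection onto $M$. We extend $f$ to a neighborhood of $M$ as $f\circ\Pi$, which does not change $\|Df\|$ on $M$. Angles between lines at different points are measured in $\rr^N$.

Inserting the intermediate images turns an unstable arc of $f^p$ into an unstable arc of $f$. Consequently, if $\mu$ is SRB for $f^p$, then $\frac1p\sum_{i<p}f^i_*\mu$ is SRB for $f$, and its basin contains that of $\mu$. So we may pass to iterates.

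In this section $m$ is a $u$-Gibbs state and $\mu=\pi_*m$. The number $\chi(m)$ is an exponent of $\mu$, so it equals $\chi^+(\mu)$ when $\chi^-(\mu)\le0$. If $\chi^-(\mu)\ge0$, then $\log|\det Df|$ is $\mu$-integrable.

Let $\nu=\int(\hat\Gamma_0)_*\Leb\,d\rho\le m$. By ergodicity, $m$ is equivalent to $\sum_n2^{-n}F^n_*\nu$. Cutting the curves $f^n\circ\Gamma_0$ into countably many immersed arcs, we obtain a finite measure $\rho'$ on unstable arcs with
\begin{equation}\label{eq:rep}
m\ \sim\ \sum_{n\ge0}2^{-n}F^n_*\nu=\int(\hat\Gamma_0)_*\Leb\,d\rho'(\Gamma).
\end{equation}

\begin{lema}\label{lem:entropy}
The entropy of $\mu$ is positive.
\end{lema}

\begin{proof}
Using balls of suitable radii, choose finite partitions $\mathcal P_k$ with diameters tending to zero, such that the $\delta$-neighborhood of $\partial\mathcal P_k$ has measure $O_k(\delta)$. By Borel--Cantelli, a typical backward orbit has the same $\mathcal P_k$-symbols in the remote past as any backward orbit exponentially asymptotic to it. If the entropy is zero, the symbols before any time $-n$ almost surely determine the symbol at time $0$. So a set of backward orbits of full measure meets each unstable arc in only finitely many parameters. This contradicts Definition \ref{def:gibbs}.
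\end{proof}

\begin{lema}\label{lem:cross}
Given $G,\theta>0$ there is $C$ with the following property. If $\gamma,\tilde\gamma:[0,1]\to M$ have first and second derivatives bounded by $G$ and speed at least $1/G$, then for all $\delta>0$,
\[
\Leb\big\{(u,\tilde u):\ |\gamma(u)-\tilde\gamma(\tilde u)|\le\delta,\ \angle(\gamma'(u),\tilde\gamma'(\tilde u))\ge\theta\big\}\le C\delta^2 ,
\]
where $\angle$ is the angle between the tangent lines.
\end{lema}

\begin{proof}
Cut both curves into boundedly many arcs on which the tangent line varies by less than $\theta/10$. On a pair of arcs that contributes to the set, the map $(u,\tilde u)\mapsto\gamma(u)-\tilde\gamma(\tilde u)$ is uniformly bi-Lipschitz.
\end{proof}

\begin{prop}\label{prop:ac}
If $\chi^-(\mu)\ge0$ and $m$ is not carried by a graph, then $\mu$ is absolutely continuous. In particular, the projection of any $u$-Gibbs state is SRB or laminar.
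\end{prop}

\begin{proof}
There are two sets of lines $V_1,V_2$ in $\rr^N$, at positive angle from each other, such that $\pi_*(m|_{V_1})$ and $\pi_*(m|_{V_2})$ are not mutually singular. Restrict the right side of \eqref{eq:rep} to $V_i$ and to the arcs that satisfy the bounds of Lemma \ref{lem:cross}, and let $\nu_i$ be its projection to $M$. For $G$ large, $\nu_0=\min(\nu_1,\nu_2)$ is not zero. The lemma gives $\int\nu_0(B(x,\delta))\,d\nu_0(x)\le C\delta^2$. By Fatou's lemma, the lower density of $\nu_0$ with respect to area is finite $\nu_0$-almost everywhere. Hence $\nu_0$ is absolutely continuous.

Thus the absolutely continuous part $\mu_{ac}$ of $\mu$ is not zero. Since $\mu$ gives no mass to the critical set, $f_*\mu_{ac}$ is absolutely continuous, so $f_*\mu_{ac}\le\mu_{ac}$. The masses are equal, so $\mu_{ac}$ is invariant, and ergodicity gives $\mu=\mu_{ac}$.
\end{proof}

\section{Other tools: Yomdin theory}\label{sec:yomdin}

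Fix $a>0$ and $L>\max(e^a,\|Df\|_\infty)$. Put $\alpha=a/\log L$ and fix an integer $r\ge80/\alpha$. Until the end of Section \ref{sec:C} we replace $f$ by a large iterate. Then
\[
\|Df\|_\infty\le\Lambda=e^\ell ,
\]
the set $A_a$ becomes $A_{\alpha\ell}$, and $\ell$ is as large as we wish in terms of $r$ and $N$.

\subsection{Subdividing a curve}

A curve $\gamma:[0,1]\to M$ is \emph{regular} if $\min|\gamma'|>0$ and $\|\gamma^{(q)}\|_\infty\le\frac1{10}\min|\gamma'|$ for $2\le q\le r$. Its \emph{size} is $\max|\gamma'|$, which is at most $1.1\min|\gamma'|$. Restrictions to subintervals are always reparametrized affinely by $[0,1]$. Restrictions of regular curves are regular.

By the chain rule we can fix $\eps\in(0,1)$ such that $\|(f\circ\gamma)^{(r)}\|_\infty\le2\Lambda v$ for every regular $\gamma$ of size $v\le\eps$. For such a curve put $k(u)=\ell-\varphi(\hat\gamma(u))\in[0,\infty]$. When $k(u)<\infty$, let $b(u)$ be the length of the largest dyadic interval containing $u$, of length at most $\frac12\Lambda^{-1/r}$, on which $f\circ\gamma$ is regular.

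\begin{lema}\label{lem:yomdin}
With $C$ depending only on $r$ and $N$,
\[
\int_{\{k<\infty\}}b^{-1/2}e^{-2(k+\ell)/r}\,du\le Ce^{-\ell/r}.
\]
\end{lema}

\begin{proof}
Put $\psi=(f\circ\gamma)'/v$ and $E_i=\{i\le k<i+1\}$. Let $h$ be the largest power of $\frac12$ not exceeding $\frac18e^{-(i+\ell)/(r-1)}$. On a dyadic interval $I$ of length $h$, let $P$ be a Taylor polynomial of $\psi$ of degree $r-2$. For $u\in E_i\cap I$ and $0\le j\le r-1$,
\[
h^j\sup_I|(\psi-P)^{(j)}|\le2\Lambda h^{r-1}\le|\psi(u)|.
\]
Let $0<\tau\le1$, and suppose $u$ is at distance at least $\tau h$ from all complex roots of the non-zero coordinates of $P$. Then $|P|\le3^r|P(u)|$ on the complex disk of radius $2\tau h$ about $u$. Cauchy's estimates and the last display give $|\psi^{(j)}|\le C(\tau h)^{-j}|\psi(u)|$ at the points of $I$ within $\tau h$ of $u$. It follows that $b(u)\ge\tau h/C$.

The excluded parameters have total measure at most $C\tau$. Hence $\int_{E_i}b^{-1/2}\le Ch^{-1/2}\le Ce^{(i+\ell)/r}$. Now sum over $i\ge0$.
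\end{proof}

Consider the maximal dyadic intervals of length at most $\frac12\Lambda^{-1/r}$ on which $f\circ\gamma$ is regular and has size at most $\eps$. The restrictions of $f\circ\gamma$ to them are the \emph{children} of $\gamma$. They cover $\{k<\infty\}$. A curve is \emph{large} if its size is at least $\eps/3$. The interval of a large child has length at least $1/(3\Lambda)$. The interval of any other child has length $b(u)$, since halving a regular curve of size greater than $\eps$ gives large curves.

On each child, $b$ is constant and $k$ varies by less than $1$. Let $W(u)$ be the supremum of $\log(1/b)-4(k+\ell)/r$ over the child containing $u$, and let $W=-\infty$ where $k=\infty$. For $\ell$ large, Lemma \ref{lem:yomdin} gives $\int_0^1e^{W/2}du\le e^{-1}$.

\subsection{The process of pieces}

Choose finitely many embedded squares in $M$ whose horizontal curves are regular and of size at most $\eps$. Choose them so that each point of $M$ lies in two squares with transverse horizontal directions. Let $(X,\lambda)$ be the disjoint union of the squares, with normalized Lebesgue measure. A point of $X$ gives a point $x_0\in M$ and a horizontal line $\xi_0$. Put $x_t=f^tx_0$ and $\xi_t=F^t\xi_0$.

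Starting from the horizontal curve $\gamma_0$, take children repeatedly. We obtain \emph{pieces} $\gamma_t$, parameters $u_t$, and affine maps $\theta_t$ of $[0,1]$ into itself with slope at most $\frac12$, such that
\begin{equation}\label{eq:rel}
\gamma_t=f\circ\gamma_{t-1}\circ\theta_t,\qquad u_{t-1}=\theta_t(u_t),\qquad\hat\gamma_t(u_t)=\xi_t.
\end{equation}
A point is discarded at the first step at which $\varphi(\xi_t)=-\infty$. Let $\cF_t$ be the $\sigma$-algebra whose atoms are the parameter intervals of the pieces of time $t$ and the individual points already discarded. These $\sigma$-algebras increase to the Borel $\sigma$-algebra. Given $\cF_t$, the parameter $u_t$ is uniformly distributed.

For $q>r$ the chain rule gives $\|\gamma_{t+1}^{(q)}\|_\infty\le\frac12\|\gamma_t^{(q)}\|_\infty+C_q$, where $C_q$ depends on bounds for lower derivatives. By induction on $q$, the closure $\cC$ of the set of all pieces is compact in $C^\infty([0,1],M)$.

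Let $k_t,o_t,W_t$ be the values of $k,\log(1/b),W$ at $(\gamma_t,u_t)$, with $W_t=-\infty$ after discarding. Then $W_t$ is $\cF_{t+1}$-measurable and
\begin{equation}\label{eq:W}
E\big[e^{W_t/2}\mid\cF_t\big]\le e^{-1},\qquad o_t\le W_t+4(k_t+\ell)/r.
\end{equation}
On any interval $I$ of times we therefore have
\begin{equation}\label{eq:loss}
\sum_{t\in I}\varphi(\xi_t)\ge0\quad\Longrightarrow\quad\sum_{t\in I}k_t\le\ell|I|\quad\text{and}\quad\sum_{t\in I}o_t\le\sum_{t\in I}W_t+\frac{\alpha\ell}{10}|I|.
\end{equation}

Let $e^{-s_t}$ be the slope of $\theta_{t+1}$, and put $D_t=\log(\eps/|\gamma_t'(u_t)|)\ge0$. Then
\begin{equation}\label{eq:D}
D_{t+1}=D_t+s_t-\varphi(\xi_t).
\end{equation}
If $\gamma_{t+1}$ is large, then $D_{t+1}\le\log4$, and we put $z_{t+1}=s_t>0$. Otherwise $s_t=o_t$, and we put $z_{t+1}=0$. The variables $z_t$ take finitely many values. The times with $z_t>0$ play the role of Burguet's geometric times. By \eqref{eq:D},
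\begin{equation}\label{eq:back}
z_t>0\quad\Longrightarrow\quad\sum_{s\le i<t}\varphi(\xi_i)\ge\sum_{s<i\le t}z_i-\log4\quad\text{for all }s<t.
\end{equation}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

Put $w_t=(\gamma_t,\theta_t,z_t)$, which is $\cF_t$-measurable. Allowing slope zero, the triples $(w_t,u_t,\xi_t)$ lie in a compact metric space. Let $\Omega$ be the compact set of bi-infinite sequences whose finite blocks are limits of blocks of actual trajectories. On $\Omega$, the implication \eqref{eq:back} and the first two relations of \eqref{eq:rel} hold. The third holds when $\gamma_t$ is non-constant, and then $\gamma_t$ is regular. Also $\xi_{t+1}=F\xi_t$ when $\varphi(\xi_t)>-\infty$.

For a compact set $\Delta\subset M$, let $\cL(\Delta)$ be the set of shift-invariant probabilities $P$ on $\Omega$ such that:
\begin{itemize}
\item $\pi\xi_0\in\Delta$ almost surely, and $\int z_0\,dP\ge0.9\,\alpha\ell$;
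\item $u_0$ is uniformly distributed and independent of $(w_t)_{t\le0}$.
\end{itemize}
These conditions are closed, so $\cL(\Delta)$ is compact. For $\cV\subset\cC$ write $P^*(\cV)=P(z_0>0,\ \gamma_0\in\cV)$.

\begin{lema}\label{lem:limit}
For almost every point of $X$ with $\limsup\frac1n\sum_{t<n}\varphi(\xi_t)>\alpha\ell$, some limit of the empirical measures of its trajectory belongs to $\cL(\omega(x_0))$.
\end{lema}

\begin{proof}
By \eqref{eq:W} and Borel--Cantelli, almost surely $\sum_{t<n}W_t\le0$ for all large $n$. If also $\sum_{t<n}\varphi(\xi_t)\ge\alpha\ell n$, then \eqref{eq:loss} and \eqref{eq:D} give $\sum_{1\le t\le n}z_t\ge0.9\,\alpha\ell n-D_0$. We take a limit along such $n$.

For the second condition, let $G$ be continuous, and Lipschitz in its last variable. Put
\[
Y_t=G(w_{t-k},\dots,w_t,u_t)-\int_0^1G(w_{t-k},\dots,w_t,u)\,du,
\]
with $Y_t=0$ after discarding. Then $E[Y_t\mid\cF_t]=0$, and $Y_t$ is within $O(2^{-j})$ of an $\cF_{t+j}$-measurable function. Hence $E[Y_tY_{t+j}]=O(2^{-j})$, and $\frac1n\sum_{t<n}Y_t\to0$ almost surely. Apply this to a countable dense family of functions $G$ for each $k$.
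\end{proof}

Every point of $A_{\alpha\ell}$ comes from a point of $X$ that satisfies the growth hypothesis of the lemma, because it has two transverse horizontal directions.

\begin{prop}\label{prop:component}
Let $P\in\cL(\Delta)$. There is a $u$-Gibbs state $m$ with $\pi_*m(\Delta)=1$ and $\chi(m)\ge\alpha\ell/2$ that has the following property. For every set $R$ of full $m$-measure, there is a large curve $\gamma\in\operatorname{supp}P^*$ with $\hat\gamma(u)\in R$ for almost every $u$.
\end{prop}

\begin{proof}
For a $P$-typical sequence, let $\mathbf m=\lim\frac1n\sum_{j<n}\delta_{\xi_{-j}}$. This is the law of $\xi_0$ under the ergodic component of the sequence. A set of components of positive weight gives $z_0$ a mean of at least $\alpha\ell/2$. For these components, \eqref{eq:back} and Birkhoff's theorem give $\int\varphi\,d\mathbf m\ge\alpha\ell/2$. In particular $\mathbf m$ is $F$-invariant and ergodic.

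On $\{z_0>0\}$ put $\Gamma_j=\gamma_{-j}\circ\theta_{-j+1}\circ\dots\circ\theta_0$. This is an unstable arc with $\kappa=\frac12$. It is determined by $(w_t)_{t\le0}$, and $\xi_{-j}=\hat\Gamma_j(u_0)$. Since $\gamma_{-j}$ is regular, the image of $\hat\Gamma_j$ has diameter $O(2^{-j})$. So on $\{z_0>0\}$ the measure $\mathbf m$ is a function of $(w_t)_{t\le0}$ alone.

It follows that after conditioning on $\mathbf m=m$, the law of $(\Gamma,u_0)$ on $\{z_0>0\}$ is still a product $\rho_m\times\Leb$. For a set of $m$ of positive probability we have $\rho_m\ne0$ and $\chi(m)\ge\alpha\ell/2$. These $m$ are $u$-Gibbs states. For almost all of them, $\rho_m$-almost every $\Gamma_0$ lies in $\operatorname{supp}P^*$. Fix one such $m$. The last assertion follows from $\int(\hat\Gamma_0)_*\Leb\,d\rho_m\le m$.
\end{proof}

Lemma \ref{lem:limit} and Propositions \ref{prop:component} and \ref{prop:ac} prove the conclusion of Theorem \ref{thm:B} almost everywhere on $A_a$. Letting $a\to0$ along a sequence completes the proof. \qed

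\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

Let $\cV\subset\cC$ be open. A time $t$ is a \emph{visit} to $\cV$ if $z_t>0$ and $\gamma_t\in\cV$. We call $\cV$ a \emph{trap} for $\mu$ if, for $\lambda$-almost every point,
\[
x_0\in\cJ\quad\text{and}\quad\sum_{t\text{ a visit}}\frac1t=\infty\quad\Longrightarrow\quad x_0\in\cB(\mu).
\]

Fix a $u$-Gibbs state $m$ with $\chi:=\chi(m)\ge\alpha\ell/2$ whose projection $\mu$ is not laminar. Then $\mu$ is SRB. A statement holds for \emph{typical curves} if there is a set $R$ of full $m$-measure such that it holds for every large $\gamma\in\cC$ with $\hat\gamma(u)\in R$ for almost every $u$. We will show that typical curves lie in traps for $\mu$, distinguishing three cases by the sign of $\chi^-(\mu)$.

\subsection{A negative exponent}

This case is classical for diffeomorphisms. We give a proof that allows critical points and $\chi^-(\mu)=-\infty$.

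\begin{prop}\label{prop:saddle}
Suppose $\chi^-(\mu)<0$. For a typical curve $\gamma$ there is $c>0$ such that $\Leb(\tilde\gamma^{-1}\cB(\mu))\ge c$ for every $\tilde\gamma$ that is $C^1$-close to $\gamma$. Consequently $\mu$ is physical, and $\gamma$ lies in a trap for $\mu$ for which the condition $x_0\in\cJ$ is not needed.
\end{prop}

\begin{proof}
The logarithm of the derivative of $F$ along the fibers is $\log|\det Df|-2\varphi$. Truncate it from below to get an integrable function $\psi$ with negative mean. Fix $\beta>0$ with $10\beta<\min(-\int\psi\,dm,-\chi^-(\mu))$.

For $m$-almost every $\xi$, with base point $x$, the following holds for all small $\kappa>0$. If $\dist(\xi',\xi)\le\kappa$ and $d_i:=|f^i\pi\xi'-f^ix|\le\kappa e^{-\beta i}$ for $i\le n$, then
\begin{equation}\label{eq:dist}
a_i:=\dist(F^i\xi',F^i\xi)\le\sqrt\kappa\,e^{-2\beta i/3}\quad(i\le n),\qquad\sum_{i\le n}|\varphi(F^i\xi')-\varphi(F^i\xi)|\le1.
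\end{equation}
Indeed $\varphi(F^i\xi)=o(i)$. So on a ball of radius $e^{-o(i)}$ about $F^i\xi$, the first two derivatives of $F$ and $\varphi$ are bounded by $e^{o(i)}$. This gives
\[
a_{i+1}\le e^{\psi(F^i\xi)}a_i+e^{o(i)}(d_i+a_i^2).
\]
Since $\sum_{j\le l<i}\psi(F^l\xi)\le-10\beta(i-j)+o(i)$, we obtain \eqref{eq:dist} by induction on $i$.

By the stable manifold theorem for maps \cite{RS}, almost every $x$ lies in the interior of a $C^1$ arc tangent to its stable line, on which $|f^iy-f^ix|\le C(x)|y-x|e^{-2\beta i}$. For typical $\gamma$ and almost every $u$, the point $\gamma(u)$ is in $\cB(\mu)$ and this arc is transverse to $\gamma$. Choose a set $Z$ of parameters of positive outer measure, away from $0$ and $1$, on which $\kappa$ and the constants describing these arcs are uniform. If $\tilde\gamma$ is $C^1$-close to $\gamma$, each $u\in Z$ has a nearby parameter $h(u)$ with
\[
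|f^i\gamma(u)-f^i\tilde\gamma(h(u))|\le\tfrac12\kappa e^{-2\beta i}\qquad(i\ge0).
\]
In particular $\tilde\gamma(h(u))\in\cB(\mu)$.

Take $u_1,u_2\in Z$ with $d=|u_1-u_2|$ small, and suppose $\tilde d=|h(u_1)-h(u_2)|\le d$. Put $S_i=\sum_{l<i}\varphi(F^l\hat\gamma(u_1))$. Let $n$ be maximal such that $de^{S_i}\le\frac16\kappa e^{-\beta i}$ for all $i\le n$. Then $de^{S_n}\ge e^{-\beta n}/C$, and $n\to\infty$ uniformly as $d\to0$. By induction on $i\le n$, estimate \eqref{eq:dist} with $\xi=\hat\gamma(u_1)$ applies to all tangent lines of $\gamma$ between $u_1$ and $u_2$, and of $\tilde\gamma$ between $h(u_1)$ and $h(u_2)$. Therefore
\[
C^{-1}de^{S_n}\le|f^n\gamma(u_1)-f^n\gamma(u_2)|\le C\tilde de^{S_n}+\kappa e^{-2\beta n}.
\]
So $\tilde d\ge d/C'$ for small $d$, with constants independent of $\tilde\gamma$. Hence the outer measure of $h(Z)$ is bounded below.

Fubini's theorem shows that $\mu$ is physical. At each visit to a small neighborhood of $\gamma$ we have $\lambda(x_0\in\cB(\mu)\mid\cF_t)\ge c$. By L\'evy's zero--one law, this neighborhood is a trap.
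\end{proof}

\subsection{Two positive exponents}

\begin{prop}\label{prop:exp}
If $\chi^-(\mu)>0$, typical curves lie in traps for $\mu$.
\end{prop}

\begin{proof}
The measure $\mu$ is absolutely continuous and $\log|\det Df|$ is integrable. By Pesin theory \cite{QXZ}, along almost every backward orbit the inverse branches of all $f^n$ are defined on a common disk, contract exponentially, and have bounded Jacobian distortion. So there are an open disk $U$, a number $c>0$, and families of inverse branches of $f^n$ on $U$ with uniform constants, whose images have total $\mu$-measure at least $c$ for each $n$. For fixed $n$ these images are disjoint.

Suppose that $U\setminus\cB(\mu)$ has positive area. Then a fixed proportion of each image lies outside $\cB(\mu)$. Take a compact $K\subset\cB(\mu)$ with $\mu(K)>1-c/2$. The images that meet $K$ lie in neighborhoods $O_n$ shrinking to $K$. Their total area is therefore at most $C\Leb(O_n\setminus K)\to0$, while their $\mu$-measure is at least $c/2$. This contradicts absolute continuity. So $U\setminus\cB(\mu)$ is a null set, and the orbit of almost every point of $\cJ$ avoids it.

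A typical curve meets the open set $\bigcup_nf^{-n}U$. Every nearby curve then meets it along a fixed interval of parameters. We conclude by L\'evy's zero--one law.
\end{proof}

\subsection{A zero exponent}

\begin{prop}\label{prop:zero}
If $\chi^-(\mu)=0$, typical curves lie in traps for $\mu$.
\end{prop}

The proof takes up this subsection. Here $\mu$ is absolutely continuous, $\chi=\chi^+(\mu)$, and $m$ is not carried by a graph. The letter $C$ denotes constants that depend only on $m$ and the data of Section \ref{sec:yomdin}, and not on the parameters chosen below.

The function $\varrho(x)=1+\log^+\|(Df_x)^{-1}\|$ is $\mu$-integrable. Choose $C_*\ge1$ such that $F$ and $\varrho\circ\pi$ are $e^{C_*\varrho(x)}$-Lipschitz on the ball of radius $e^{-C_*\varrho(x)}$ about any line at a non-critical point $x$. Put $c'=\big(3C_*(1+\int\varrho\,d\mu)\big)^{-1}$.

For each small $\delta$, fix a partition of $M$ into \emph{cells} of diameter at most $\delta$, each containing a ball of radius $\delta/4$. For any cell $Q'$ and integers $q\ge1$, $i\ge0$,
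\begin{equation}\label{eq:crude}
\{x\in f^{-q}Q':\ \|(Df^q_x)^{-1}\|\le e^i\}\ \text{ meets at most $e^{C(q+i)}$ cells.}
\end{equation}
To see this, cover $M$ by balls of radius $e^{-C(q+i)}$. On each ball that meets the set, $f^q$ is injective and its inverse is $2e^i$-Lipschitz.

\subsubsection{A direction has few pasts}

The first step of the next proof is Ledrappier's entropy argument \cite{Led}.

\begin{lema}\label{lem:few}
There is $c\in(0,1)$ with the following property. For all $\eta,\eta'>0$ and all large $p$, there are a compact $K_0\subset\PM$ with $m(K_0)>1-\eta'$, an open $\cN_0\supset K_0$, and $\theta>0$ such that, for all small $\delta$, all cells $Q'$ and all lines $\Theta$:
\begin{enumerate}
\item $\sum_{i<p}\varphi\circ F^i\ge(\chi-2\eta)p$ on $\cN_0$;
\item $\pi\cN_0\cap f^{-p}Q'$ meets at most $Ce^{(\chi+5\eta)p}$ cells;
\item $\pi\{\xi\in\cN_0:\ \pi F^p\xi\in Q',\ \angle(F^p\xi,\Theta)<\theta\}$ meets at most $Ce^{(\chi-c+5\eta)p}$ cells.
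\end{enumerate}
\end{lema}

\begin{proof}
Both $f$ and $F$ are countable-to-one off null sets. Let $J_\mu,J_m\ge1$ be their Jacobians with respect to $\mu$ and $m$. The function $\log J_\mu$ differs from $\log|\det Df|$ by the coboundary of the logarithm of the density of $\mu$. This coboundary has an integrable lower bound, so its mean is zero. For the stationary process defined by $m$, we get
\[
\int\log J_m\,dm=H(x_{-1}\mid\xi_0)\le H(x_{-1}\mid x_0)=\int\log J_\mu\,d\mu=\chi.
\]
Suppose equality holds. Then $x_{-1}$ and $\xi_0$ are independent given $x_0$, so the conditional measures of $m$ on the fibers satisfy $F_*m_x=m_{fx}$. The exponents are distinct and $m_x$ gives no mass to the slow Oseledets line $E^-(x)$. Hence $\iint\angle\,dm_{f^nx}\,dm_{f^nx}\to0$ almost everywhere. By recurrence $m_x$ is a Dirac mass, a contradiction. So $\int\log J_m\,dm<\chi-c$ for some $c\in(0,1)$.

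Off a null set, the reciprocals of the Jacobian sum to at most $1$ over the preimages of any point. By the theorems of Birkhoff and Oseledets, for large $p$ there is a compact $K_0$ with $m(K_0)>1-\eta'$ such that:
\begin{itemize}
\item $F^p$ is at most $e^{(\chi-c)p}$-to-one on $K_0$, and $f^p$ is at most $e^{(\chi+\eta)p}$-to-one on $\pi K_0$;
\item $\sum_{i<p}\varphi\circ F^i\ge(\chi-\eta)p$ on $K_0$, and $\|(Df^p)^{-1}\|\le e^{\eta p}$ on $\pi K_0$.
\end{itemize}
Take $\cN_0$ small. By compactness, the points of $\cN_0$ that $F^p$ sends into a given set of small diameter lie near at most $e^{(\chi-c)p}$ points of $K_0$. Near the base point of each, $f^p$ has an $e^{2\eta p}$-Lipschitz inverse, so the preimage of $Q'$ meets at most $Ce^{4\eta p}$ cells. This proves (3). The same argument on $M$ proves (2), and (1) holds by continuity.
\end{proof}

\subsubsection{Choice of parameters}

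We make the following choices, in this order.

\begin{enumerate}
\item[(i)] Take $\tau>0$ small in terms of $c,c',C$, and put $\tau'=c'\tau/3$.
\item[(ii)] Take an integer $j$ with $(1+\tau')^j\ge1/\tau$. Take $\kappa>0$ with $(1-2\kappa)^j\ge0.9$ and $(1-2\kappa)(1+\tau')\ge1+\tau'/2$.
\item[(iii)] Take $\eta>0$ much smaller than $\tau^2$, and $H_0\ge1$ with $\int(\varrho-H_0)^+d\mu\le\eta$.
\item[(iv)] Take $p$ large, with $\eta p\ge1+\log(1/\kappa)$. Take $K_0,\cN_0,\theta$ from Lemma \ref{lem:few} with $\eta'=\eta/H_0$.
\item[(v)] Let $C_\times\ge1$ be the constant of Lemma \ref{lem:cross} for the angle $\theta$ and regular curves of size between $\eps e^{-4\ell p}$ and $\eps$. Put $B=C_\times(\kappa\eta)^{-2}$.
\item[(vi)] By the theorems of Lusin and Egorov, take a compact $K\subset K_0$ with $m(K)>1-\eta/H_0$, and $\theta_0>0$, such that:
\begin{itemize}
\item on $K$, the empirical measures converge uniformly to $m$, and the Birkhoff averages of $\varrho$ and $(\varrho-H_0)^+$ converge uniformly to their means;
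\item $E^-$ is continuous on $\pi K$ and makes angle at least $3\theta_0$ with the lines of $K$;
\item for $y\in\pi K$, the image under $F^n$ of the set of lines at angle at least $\theta_0$ from $E^-(y)$ has diameter tending to zero, uniformly in $y$.
\end{itemize}
In particular $\pi K\subset\cB(\mu)$.
\item[(vii)] Take an open $O\supset\pi K$ for which $B\Leb(O\setminus\pi K)$ is very small. Take an open $\cN\supset K$ with $\overline\cN\subset\cN_0\cap\pi^{-1}O$. We require that each line of $\cN$ make angle at least $2\theta_0$ with $E^-(y)$ for all $y\in\pi K$ near its base point.
\end{enumerate}

Let $\beta:\PM\to[0,1]$ be Lipschitz, equal to $0$ on $K$ and to $1$ outside $\cN$. The \emph{cost} of a line is
\[
\zeta=H_0\beta+(\varrho\circ\pi-H_0)^+ ,
\]
and $\int\zeta\,dm\le2\eta$. Write $\zeta_t=\zeta(\xi_t)$. Then
\begin{equation}\label{eq:bad}
\mathbf 1_{\xi_t\notin\cN}\le\zeta_t,\qquad\mathbf 1_{\xi_t\notin\cN}\sum_{i<p}\varrho(x_{t+i})\le p\zeta_t+\sum_{i<p}\zeta_{t+i}=:p\,\bar\zeta_t.
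\end{equation}

\begin{lema}\label{lem:window}
Let $n$ be large. If $\xi\in\cN$ and $\dist(\pi\xi,\pi K)\le e^{-n/c'}$, then $\sum_{i<n}\zeta(F^i\xi)\le3\eta n$.
\end{lema}

\begin{proof}
There is a line $\xi^*$ at a point $y\in\pi K$, within $Ce^{-n/c'}$ of $\xi$ and at angle at least $\theta_0$ from $E^-(y)$. By (vi), $\sum_{i<n}\zeta(F^i\xi^*)\le\frac52\eta n$ and $C_*\sum_{i\le n}\varrho(f^iy)\le n/(3c')$. By the choice of $C_*$, the orbits of $\xi$ and $\xi^*$ stay within $Ce^{-2n/(3c')}$ of each other for $n$ steps. Their total costs differ by $o(1)$.
\end{proof}

\subsubsection{High density does not last}

We will restart the subdivision from large pieces. A \emph{start} is a probability $\lambda'$ under which $\gamma_0$ is large and $u_0$ is uniform given $\cF_0$. Time is counted from the start.

Let $T$ be large, $T'=\lfloor(1-\tau'/2)T\rfloor$ and $s\le\tau T$. Consider events $Y\in\cF_s$ and $Z\subset Y$ such that
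\begin{equation}\label{eq:hyp}
\lambda'(Z)\ge\kappa\lambda'(Y),\qquad\lambda'(Z)\ge T^{-3},\qquad\sum_{t\le T'}\zeta_t\le11\eta T\ \text{ on }Z.
\end{equation}
Let $\Pb=\lambda'(\,\cdot\mid Z)$, with expectation $\Eb$ and Shannon entropy $H$. Let $Q_t$ be the cell containing $x_t$. A cell $Q$ is \emph{heavy} at time $t$ if $\Pb(Q_t=Q)>B\delta^2$. Put
\[
h_t=\Pb(Q_t\text{ is heavy}),\qquad d_t=2\log(1/\delta)-H(Q_t),\qquad\bar d_t=\frac1p\sum_{i<p}d_{t+i}.
\]
Then
\begin{equation}\label{eq:dh}
-C\le d_t\le2h_t\log(1/\delta)+\log B.
\end{equation}

\begin{lema}\label{lem:key}
The following hold for all large $T$ and all small $\delta$. The two thresholds are independent of each other and of $\lambda',s,Y,Z$.
\begin{enumerate}
\item For $s\le t_1\le T'-p$, we have $c\sum_{t=t_1+p}^{T'}h_t\le\bar d_{t_1}+C\eta T$.
\item $\bar d_s\le\bar d_0+C\tau T$.
\item For $t\le T'$, we have $\Pb\big(\xi_t\in\cN,\ \dist(x_t,\pi K)\le\delta\big)\ge\frac34-h_t-\Eb\zeta_t$.
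\end{enumerate}
\end{lema}

\begin{proof}
The cells that meet $\pi\cN$ and miss $\pi K$ lie in $O\setminus\pi K$. Those that are not heavy have total probability at most $CB\Leb(O\setminus\pi K)\le\frac14$. This proves (3). We prove (1) and (2) in four steps.

\smallskip
\emph{Step 1: most pieces are not too small.} Call the time $t$ \emph{nice} if $D_t\le4\ell p$, and put $n_t=\Pb(t\text{ is not nice})$. We claim that
\begin{equation}\label{eq:nice}
\sum_{t\le T'}n_t\le C\eta T.
\end{equation}
Put $V_t=(\sum_{i<p}W_{t+i})^+$. If no piece at a time in $(t,t+p]$ is large, then $D_{t+p}=D_t+\sum_{i<p}(o_{t+i}-\varphi(\xi_{t+i}))$. Otherwise $D_{t+p}\le\log4+\sum_{i<p}(o_{t+i}+k_{t+i})$. When $\xi_t\in\cN$, apply \eqref{eq:loss}, Lemma \ref{lem:few}(1) and $\alpha\ell/10\le\chi/5$. When $\xi_t\notin\cN$, apply \eqref{eq:W}, $k_i\le\ell+\varrho(x_i)$ and \eqref{eq:bad}. In all cases,
\[
D_{t+p}\le\max(3\ell p,\ D_t-\chi p/2)+V_t+Cp\,\bar\zeta_t.
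\]
With $y_t=(D_t-3\ell p)^+$, and since $\chi\le\ell$, this gives
\[
\tfrac12\chi p\,\mathbf 1_{D_t>4\ell p}\le y_t-y_{t+p}+V_t+Cp\,\bar\zeta_t.
\]
Since $\gamma_0$ is large, we also have $y_t\le V_0+C\sum_{i<p}\varrho(x_i)$ for $t<p$.

By \eqref{eq:W}, the $\lambda'$-mean of $e^{V_t/2}$ given $\cF_t$ is at most $2$, and $V_t$ is $\cF_{t+p}$-measurable. Apply Jensen's inequality to the sum of the $V_t$ over each residue class modulo $p$, using $\lambda'(Z)\ge T^{-3}$. We get $\Eb\sum_{t\le T'-p}V_t\le2T+O_p(\log T)$, and likewise $\Eb V_0=O(\log T)$. Summing the last display proves \eqref{eq:nice}, because $1/p\le\eta$.

\smallskip
\emph{Step 2: a heavy cell determines the direction.} Let $t\ge s$ and $\lambda_Y=\lambda'(\,\cdot\mid Y)$. Under $\lambda_Y$ the parameter $u_t$ is uniform given $\cF_t$, and $\Pb\le\lambda_Y/\kappa$. Take two independent samples of $\Pb$. Let $a_Q$ be the probability that at time $t$ both are nice, lie in $Q$, and have lines at angle at least $\theta$. Lemma \ref{lem:cross} gives $\sum_Qa_Q\le C_\times\kappa^{-2}\delta^2$.

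Put $p_Q=\Pb(t\text{ nice},\,Q_t=Q)$. When $p_Q>0$, averaging gives a line $\Theta_t(Q)$ with
\[
\Pb\big(t\text{ nice},\ Q_t=Q,\ \angle(\xi_t,\Theta_t(Q))\ge\theta\big)\le a_Q/p_Q.
\]
When $p_Q=0$, choose $\Theta_t(Q)$ arbitrarily. Over the cells with $p_Q\ge\eta B\delta^2$, these probabilities sum to at most $\eta$, by (v). Over the remaining heavy cells, $\sum p_Q\le\eta$. Call $t$ \emph{aligned} if $\angle(\xi_t,\Theta_t(Q_t))<\theta$. We have shown that
\begin{equation}\label{eq:aligned}
\Pb(t\text{ is aligned})\ge h_t-n_t-2\eta.
\end{equation}

\smallskip
\emph{Step 3: the entropy of the past.} For $t\le T'-p$ put $e_t=\eta+n_t+n_{t+p}+\Eb\bar\zeta_t$. By \eqref{eq:hyp} and \eqref{eq:nice}, $\sum_te_t\le C\eta T$. Let $t\ge s$, and distinguish three events:
\begin{itemize}
\item $\xi_t\in\cN$ and $t+p$ is aligned;
\item $\xi_t\in\cN$ and $t+p$ is not aligned;
\item $\xi_t\notin\cN$.
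\end{itemize}
Given $Q_{t+p}$, count the possible cells $Q_t$ using Lemma \ref{lem:few}(3), Lemma \ref{lem:few}(2) and \eqref{eq:crude} respectively. In the third case we also condition on $\lceil\log^+\|(Df^p_{x_t})^{-1}\|\rceil$. The entropy of a non-negative integer variable is at most its mean plus $1$. With \eqref{eq:bad} and \eqref{eq:aligned} we obtain
\begin{equation}\label{eq:past}
H(Q_t\mid Q_{t+p})\le p\,(\chi-c\,h_{t+p}+Ce_t).
\end{equation}
For $t<s$, the same count without alignment gives $H(Q_t\mid Q_{t+p})\le p(\chi+Ce_t)$.

\smallskip
\emph{Step 4: the entropy of the future.} Let $t\ge s$, and let $G$ be the event that $t$ is nice and $\xi_t\in\cN$. Consider a piece $\gamma_t$ of size $v$ that has a point of $G$ in the cell $Q$. For small $\delta$, its part in $Q$ lies on a short arc. By Lemma \ref{lem:few}(1), $f^p$ maps this arc to an almost straight arc and expands it by at least $e^{(\chi-2\eta)p}$. So the parameters with $Q_t=Q$ and $Q_{t+p}=Q'$ have measure at most $Ce^{-(\chi-2\eta)p}\delta/v$. The parameters with $x_t$ in the $2\delta$-neighborhood $Q^*$ of $Q$ have measure at least $\delta/v$. Hence
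\[
\Pb(G,\ Q_t=Q,\ Q_{t+p}=Q')\le C\kappa^{-1}e^{-(\chi-2\eta)p}\lambda_Y(x_t\in Q^*).
\]
Now keep only the contribution of $G$ to $H(Q_{t+p},\mathbf 1_G\mid Q_t)$. Using $\log y\le y$ for $y=\lambda_Y(x_t\in Q^*)/\Pb(Q_t=Q)$, we get
\[
H(Q_{t+p}\mid Q_t)+\log2\ge(\chi-2\eta)p\,\Pb(G)-\log(C/\kappa)-\sum_Q\lambda_Y(x_t\in Q^*).
\]
The last sum is at most $C$. By (iv), $H(Q_{t+p}\mid Q_t)\ge p(\chi-Ce_t)$.

\smallskip
Finally,
\[
p(\bar d_{t+1}-\bar d_t)=d_{t+p}-d_t=H(Q_t\mid Q_{t+p})-H(Q_{t+p}\mid Q_t).
\]
So $\bar d_{t+1}-\bar d_t$ is at most $-c\,h_{t+p}+Ce_t$ for $t\ge s$, and at most $\chi+Ce_t$ for $t<s$. Summing gives (1) and (2).
\end{proof}

\subsubsection{Orbits of low cost continue}

Let $T_0$ be large and $T_{i+1}=\lceil(1+\tau')T_i\rceil$. A piece of time $T=T_i$ is \emph{cheap} if it contains a point with $\sum_{t<T}\zeta_t\le10\eta T$. That point has $\varrho(x_t)\le H_0+10\eta T$ for $t<T$. Up to time $T'$, the lines of all other points of the piece are within $C2^{-\tau'T/2}$ of its lines. Since $\eta$ is much smaller than $\tau'$, every point of a cheap piece satisfies
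\begin{equation}\label{eq:cheap}
\sum_{t\le T'}\zeta_t\le10\eta T+1.
\end{equation}
Let $S_i\in\cF_{T_i}$ be the event that the pieces of times $T_0,\dots,T_i$ all exist and are cheap. For a start on a single curve, put $q_i=\lambda'(S_i)$.

\begin{lema}\label{lem:survive}
For a typical curve $\gamma$ there are $T_0$ and a neighborhood $\cV$ of $\gamma$ such that, for a start on any large curve of $\cV$, we have $q_0\ge1-2\kappa$ and $q_{i+1}\ge(1-2\kappa)q_i$ for all $i$.
\end{lema}

\begin{proof}
The Birkhoff averages of $\zeta$ converge to $\int\zeta\,dm\le2\eta$ at almost every tangent line of $\gamma$. So for large $T_0$ there is a compact set of parameters, of measure greater than $1-2\kappa$, on which $\sum_{t<T_i}\zeta_t\le3\eta T_i$ for $i\le j$. By continuity, $q_j\ge1-2\kappa$ on a neighborhood $\cV$ of $\gamma$. This settles the indices $i<j$.

Let $i\ge j$ and assume the conclusion for smaller indices. Then $q_i\ge0.9\,q_{i-j}$, so it is enough to show that $q_i-q_{i+1}<\kappa q_{i-j}$. Suppose not. Put
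\[
T=T_i,\quad s=T_{i-j},\quad Y=S_{i-j},\quad Z=S_i\setminus S_{i+1},\quad\delta=e^{-\tau T}.
\]
By (ii), the products $q_lT_l$ increase for $l\le i$, so $\lambda'(Z)\ge T^{-3}$. With \eqref{eq:cheap}, this gives \eqref{eq:hyp}.

We apply Lemma \ref{lem:key}(1) twice. With $t_1=s$ and \eqref{eq:dh}, it gives $\sum_{t=s+p}^{T'}h_t\le3\tau T/c$. So some block of $p$ consecutive times in $[s+p,T/2]$ has an average of $h_t$ at most $12\tau/c$. If $t_1$ is its first time, \eqref{eq:dh} gives $\bar d_{t_1}\le24\tau^2T/c+\log B$. The second application then gives
\[
\sum_{t=t_1+p}^{T'}(h_t+\Eb\zeta_t)\le25\tau^2T/c^2.
\]
The interval $[(1-\tau')T,T']$ contains at least $\tau'T/3=c'\tau T/9$ integers. Since $\tau$ is small, it contains a time $t$ with $h_t+\Eb\zeta_t<\frac14$.

By Lemma \ref{lem:key}(3), a subset of $Z$ of positive measure has $\xi_t\in\cN$ and $\dist(x_t,\pi K)\le\delta$. Put $n=T_{i+1}-t$, so that $\tau'T\le n\le3\tau'T=c'\log(1/\delta)$. On this subset, \eqref{eq:cheap} and Lemma \ref{lem:window} give
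\[
\sum_{l<T_{i+1}}\zeta_l\le10\eta T+1+9\eta\tau'T\le10\eta T_{i+1}.
\]
So the subset lies in $S_{i+1}$, which contradicts the definition of $Z$.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:zero}}

We show that the set $\cV$ of Lemma \ref{lem:survive} is a trap. Since $\varrho\le1+\log(\Lambda^2/|\det Df|)$, the Birkhoff averages of $\varrho$ are bounded at each point of $\cJ$. So if $\cV$ is not a trap, there are $C_0$ and a set $X_0\subset X$ of positive measure on which
\[
x_0\notin\cB(\mu),\qquad\sum_{t\text{ a visit}}\frac1t=\infty,\qquad\sum_{t<n}\varrho(x_t)\le C_0n\quad(n\ge1).
\]
Fix $C_1$ much larger than $C_0/\tau$. For large $n$, let $i=i(n)$ be the least index with $T_i\ge C_1n$, and put $T(n)=T_i$ and $s(n)=T_{i-j}$. At a visit $n$, let $S_l^n$ and $q_l^n$ be the events and probabilities defined above for the start on $\gamma_n$. Let $E_n$ be the event that $n$ is a visit and $\lambda(S^n_i\mid\cF_{n+s(n)})\ge\frac12$. Then $E_n\subset S^n_{i-j}$, and at each visit
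\begin{equation}\label{eq:En}
\lambda(E_n\mid\cF_n)\ge q^n_i-\tfrac12q^n_{i-j}\ge0.4\,q^n_i.
\end{equation}

\emph{Almost every point of $X_0$ lies in infinitely many $E_n$.} At a visit $n$, let $R_n$ be the first $T_l$ with $l\le i(n)$ for which $S^n_l$ fails, or $T(n)$ if there is none. By Lemma \ref{lem:survive} and (ii), $q_l^nT_l$ grows geometrically in $l$. Hence
\begin{equation}\label{eq:Rn}
E[R_n\mid\cF_n]\le T_0+\sum_{l<i}q^n_lT_{l+1}\le C_2\,q^n_i\,n,
\end{equation}
with $C_2$ independent of $n$ and of the piece.

Let $n_1$ be the first visit after a large fixed time, and let $n_{k+1}$ be the first visit at or after $n_k+R_{n_k}$. These are stopping times, and $R_{n_k}$ and $E_{n_k}$ are determined by time $n_{k+1}$. Every visit from $n_1$ on lies in some interval $[n_k,n_k+R_{n_k})$. So $\sum_kR_{n_k}/n_k=\infty$ on $X_0$. Almost surely on $X_0$, the series of conditional means then diverges too. By \eqref{eq:En} and \eqref{eq:Rn}, $\sum_k\lambda(E_{n_k}\mid\cF_{n_k})=\infty$. The conditional Borel--Cantelli lemma proves the assertion.

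Now put $Y_n=E_n\cap\{\lambda(X_0\mid\cF_{n+s(n)})\ge0.9\}$. By L\'evy's zero--one law, almost every point of $X_0$ lies in infinitely many $Y_n$. So $\lambda(Y_n)\ge n^{-2}$ for infinitely many $n$. Fix a large such $n$. Let $\lambda'$ be $\lambda$ conditioned on $n$ being a visit, with time counted from $n$. Put
\[
T=T(n),\quad s=s(n),\quad Y=Y_n,\quad Z=Y_n\cap X_0\cap S^n_{i(n)}.
\]
Then $\lambda(Z)\ge0.4\,\lambda(Y)$, and \eqref{eq:hyp} holds.

This time we let $\delta\to0$. Under $\Pb$, the original point $x_0$ has density at most $Cn^2$ with respect to area. So at the original time $0$, the quantity $2\log(1/\delta)-H(Q_0)$ is at most $C\log n$. By \eqref{eq:crude} with $q=1$, each step increases it by at most $C\,\Eb\varrho(x_t)$. In the time counted from $n$, we therefore have
\[
\bar d_0\le C\log n+CC_0(n+p)\le\tau T
\]
for every small $\delta$. Parts (1) and (2) of Lemma \ref{lem:key} give $\sum_{t=s+p}^{T'}(h_t+\Eb\zeta_t)\le C\tau T/c$. Some term is thus less than $\frac14$, and part (3) gives
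\[
\Pb\big(\dist(x_t,\pi K)\le\delta\text{ for some }t\le T\big)\ge\tfrac12.
\]
Let $\delta\to0$. At least half of the orbits of $Z$ enter $\pi K\subset\cB(\mu)$. This contradicts $Z\subset X_0$. \qed

\subsection{Conclusion}

Propositions \ref{prop:component}, \ref{prop:saddle}, \ref{prop:exp} and \ref{prop:zero} give the following.

\begin{prop}\label{prop:trap}
If $\Delta$ carries no laminar measure, every $P\in\cL(\Delta)$ satisfies $P^*(\cV)>0$ for some trap $\cV$ of an SRB measure.
\end{prop}

Since $\cC$ is separable, the union of all these traps is the union of countably many of them. Take a typical $x\in A_{\alpha\ell}\cap\cJ$ such that $\omega(x)$ carries no laminar measure. Lemma \ref{lem:limit} gives a limit $P\in\cL(\omega(x))$, and $P^*$ charges one of these countably many traps. The trap is open, so the visits to it have positive upper density, and the sum of their reciprocals diverges. Hence $x$ is in the basin of an SRB measure. Letting $a\to0$ along a sequence proves Theorem \ref{thm:C}. \qed

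\section{Proof of Theorem \ref{thm:D}}\label{sec:D}

We use two further results from the literature.

The first is the inequality of Liao and Wang \cite{LW} for $C^{1+\alpha}$ maps, with critical points allowed. It says that entropy is at most the folding entropy minus the sum of the negative exponents. The folding entropy is the conditional entropy of a point given its image.

The second follows from \cite[Theorems 1.1 and 1.2]{DMMPR}. Let $\nu$ be a finite measure on a Carnot group whose first layer has dimension two. Suppose $\nu$ is absolutely continuous with respect to each of two averages of length measures on smooth horizontal curves, and the tangent lines of the two families lie in disjoint closed sets of directions. Then the decomposability bundle of $\nu$ is the whole group, and $\nu$ is absolutely continuous with respect to Haar measure.

\subsection{Contact of infinite order}

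\begin{lema}\label{lem:contact}
If $f$ has a laminar measure, there are unstable arcs $\Gamma,\tilde\Gamma$ of $f$ and parameters $u,\tilde u$ such that:
\begin{itemize}
\item the point $x=\Gamma_0(u)=\tilde\Gamma_0(\tilde u)$ is not periodic;
\item $\Gamma_0$ and $\tilde\Gamma_0$ have contact of infinite order at $x$;
\item $\Gamma_1(u)\ne\tilde\Gamma_1(\tilde u)$.
\end{itemize}
\end{lema}

\begin{proof}
Let $\mu$ be laminar for the iterate $g$, and take $\rho'$ from \eqref{eq:rep}. We claim that, $\rho'\times\Leb$-almost everywhere, the unparametrized $k$-jet of $\Gamma_0$ at $u$ is a function of the point $\Gamma_0(u)$. For $k=1$ this is the definition of a laminar measure.

Assume the claim for some $k\ge1$, and work in charts where the arcs are graphs. The space of $k$-jets of graphs is $\rr^{k+2}$, with coordinates $(x,y_0,\dots,y_k)$. It is a Carnot group with horizontal fields $X_1=\partial_x+\sum_{i<k}y_{i+1}\partial_{y_i}$ and $X_2=\partial_{y_k}$. The lift of the graph of a function $\phi$ is tangent to $X_1+\phi^{(k+1)}X_2$.

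If the claim failed for $k+1$, two families of lifted arcs, with $\phi^{(k+1)}$ in disjoint compact intervals, would carry a common non-zero measure. By \cite{DMMPR} this measure would be absolutely continuous in $\rr^{k+2}$. But it is carried by a graph over the $(x,y_0)$-plane, which is a null set. The claim follows.

So almost every $y$ has a well-defined infinite jet, realized by an unstable arc. The family \eqref{eq:rep} contains its own images, so $g$ maps the jet at $y$ to the jet at $g(y)$. By Lemma \ref{lem:entropy} and \cite{LW}, the folding entropy of $\mu$ is positive. Hence there are two distinct typical points with the same non-periodic image, and $Dg$ is invertible at both. The images of their arcs have contact of infinite order. View these images as unstable arcs of $f$, and shift the indices so that the two pasts first differ at index $1$.
\end{proof}

Since $x$ is not periodic, the point $\Gamma_1(u)$ differs from $\Gamma_j(u)$ for all $j\ge2$ and from $\tilde\Gamma_j(\tilde u)$ for all $j\ge1$. From now on, the arcs and their derivatives are evaluated at $u$ and $\tilde u$. Let $\mathbf n\in T_xM$ be a unit normal to $\Gamma_0$.

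\subsection{The perturbation}

Consider the following countable collection of data: a rational $\kappa\in(0,1)$; positive integers $L,r,G,D$ with $L\kappa^r\le\frac12$ and $\kappa^{D/2}\le(100G^4)^{-1}$; rational vectors $e,\zeta\in\rr^N$ of norm at most $1$; and a ball $U\subset\rr^N$ with rational center and radius. Let $\mathcal K$ be the set of maps with $\|Df\|_\infty\le L-1$ that have arcs as in Lemma \ref{lem:contact}, of rate $\kappa$, such that:
\begin{itemize}
\item $|\Gamma_j^{(q)}|$ and $|\tilde\Gamma_j^{(q)}|$ are at most $G\kappa^{qj}$ for $1\le q\le r$ and all $j$;
\item $|\Gamma_0'|$, $|\tilde\Gamma_0'|$ and $|\langle\zeta,\Gamma_1'\rangle|$ are at least $1/G$, and $|\langle e,\mathbf n\rangle|\ge\frac12$;
\item $\Gamma_1\in U$, while $\Gamma_2,\dots,\Gamma_D$ and $\tilde\Gamma_1,\dots,\tilde\Gamma_D$ lie outside the doubled ball $2U$.
\end{itemize}
Every map with a laminar measure belongs to one of these sets. It is enough to show that $\mathcal K$ is nowhere dense.

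Take $f$ in the closure of $\mathcal K$ and an integer $Q\ge2r$. Let $b:\rr^N\to[0,1]$ be smooth, equal to $1$ on $U$ and supported in $2U$. For large $\omega$ put
\[
f_\omega(y)=\Pi\big(f(y)+\omega^{-Q}b(y)\cos(\omega\langle\zeta,y\rangle)\,e\big).
\]
Then $f_\omega\to f$ in $C^{Q-1}$, and $Q$ is arbitrary. So it suffices to show that, for large $\omega$, no map $\tilde f$ sufficiently $C^{Q+2}$-close to $f_\omega$ belongs to $\mathcal K$.

Suppose that $\tilde f\in\mathcal K$, and extend it off $M$ as $f_\omega+(\tilde f-f_\omega)\circ\Pi$. Implied constants below are independent of $\omega$. On $M$ we have $\|D\tilde f\|\le L$, and the derivatives of order at most $Q$ are $O(1)$. For $q\in\{Q+1,Q+2\}$,
\begin{equation}\label{eq:top}
D^q\tilde f_y(v,\dots,v)=\omega^{q-Q}b(y)\cos^{(q)}(\omega\langle\zeta,y\rangle)\,\langle\zeta,v\rangle^q\,D\Pi_{f(y)}e+O(\omega^{q-Q-1}|v|^q).
\end{equation}

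Differentiating $\Gamma_j=\tilde f\circ\Gamma_{j+1}$ gives $\Gamma_j^{(q)}=D\tilde f\,\Gamma_{j+1}^{(q)}+R_{j+1}$, where $R_{j+1}$ involves only derivatives of $\Gamma_{j+1}$ of order less than $q$. For $q>r$ we can iterate this relation, since $L^i|\Gamma_i^{(q)}|\to0$:
\[
\Gamma_j^{(q)}=\sum_{i>j}D\tilde f^{\,i-j-1}R_i.
\]
By induction on $q$, we get $\Gamma_j^{(q)}=O(\kappa^{qj})$ for $q\le Q$, and $\Gamma_j^{(Q+1)}=O(\omega\kappa^{(Q+1)j})$. For $q\in\{Q+1,Q+2\}$ it follows that
\begin{equation}\label{eq:series}
\Gamma_0^{(q)}=\sum_{i\ge1}D\tilde f^{\,i-1}D^q\tilde f(\Gamma_i',\dots,\Gamma_i')+O(\omega^{q-Q-1}).
\end{equation}
The same holds for $\tilde\Gamma$.

Contact of infinite order means that $\Gamma_0=\tilde\Gamma_0\circ h$ as formal power series. Here $|h'|\le G^2$, the derivatives of $h$ of order at most $Q$ are $O(1)$, and $h^{(Q+1)}=O(\omega)$. Taking normal components, for $q\in\{Q+1,Q+2\}$ we get
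\begin{equation}\label{eq:normal}
\langle\mathbf n,\Gamma_0^{(q)}\rangle-(h')^q\langle\mathbf n,\tilde\Gamma_0^{(q)}\rangle=O(\omega^{q-Q-1}).
\end{equation}

Choose $q\in\{Q+1,Q+2\}$ with $|\cos^{(q)}(\omega\langle\zeta,\Gamma_1\rangle)|\ge\frac12$. Insert \eqref{eq:top} and \eqref{eq:series} into \eqref{eq:normal}, and divide by $\omega^{q-Q}$. The term $i=1$ of $\Gamma$ has absolute value at least $G^{-q}/6$. All other leading terms have $i>D$. Since $L\kappa^q\le\min(\frac12,\kappa^{q/2})$, their total is at most
\[
2G^{2q}\sum_{i>D}L^i(G\kappa^i)^q\le2(G^3\kappa^{D/2})^q\le2(100G)^{-q}.
\]
The errors are $O(1/\omega)$. For large $\omega$ this is a contradiction, and Theorem \ref{thm:D} follows. \qed

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

Item (1) follows from Theorem \ref{thm:B}, since $\omega(x)\subset\Delta$ for $x\in\Delta$. The last assertion is Theorem \ref{thm:D}.

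For item (2), fix $a$ and use the setting of Section \ref{sec:yomdin}. For each trap $\cV$ of an SRB measure, the set $\{P:P^*(\cV)>0\}$ is open. By Proposition \ref{prop:trap}, these sets cover the compact space $\cL(\Delta)$. Take a finite subcover, given by traps $\cV_1,\dots,\cV_k$ for SRB measures $\mu_1,\dots,\mu_k$. By Lemma \ref{lem:limit}, almost every point of $\Delta\cap A_a$ has a trajectory that visits some $\cV_i$ with positive upper density. Almost every such point that lies in $\cJ$ therefore belongs to $\cB(\mu_1)\cup\dots\cup\cB(\mu_k)$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
In case (1), every ergodic measure on $\Delta$ with $\chi^+>0$ has $\chi^-<0$. So $\Delta$ carries no laminar measure, and all the traps used above come from Proposition \ref{prop:saddle}. They do not require $x_0\in\cJ$.

In case (2), $\cJ=M$ and $A_a=M$ for some $a>0$. By Theorem \ref{thm:A}, the basins of finitely many SRB measures have full area. Hence there is no other physical measure.
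\end{proof}

\end{document}
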